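\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{microtype}
\usepackage{hyperref}

\title[Finite quotients and $\ell^2$-Betti numbers]{Groups with the same finite quotients and arbitrary $\ell^2$-Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E18 (Primary), 20F55, 20J05 (Secondary)}
\keywords{L2-Betti numbers, profinite completion, Coxeter groups, Grothendieck pairs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand*{\Z}{\mathbb Z}
\newcommand*{\C}{\mathbb C}
\newcommand*{\Zh}{\widehat{\mathbb Z}}
\newcommand*{\cN}{\mathcal N}
\newcommand*{\bt}{b^{(2)}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

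\begin{document}

\begin{abstract}
We construct finitely generated residually finite groups, all with the same profinite completion, whose $\ell^2$-Betti numbers in positive degrees run through all sequences in $[0,\infty]$ with finite first term. In particular, the vanishing of the first $\ell^2$-Betti number is not a profinite invariant. Among finitely presented groups, finitely many finitely supported sequences of nonnegative rationals occur for a common profinite completion if and only if they agree in degree one.
\end{abstract}

\maketitle

\section{Introduction}

The profinite completion $\widehat\Gamma$ of a finitely generated group $\Gamma$ carries the same information as the set of finite quotients of $\Gamma$. An invariant of finitely generated residually finite groups is said to be \emph{profinite} if it can be read off from the completion, and the same term is used relative to smaller classes of groups. The invariants considered here are the $\ell^2$-Betti numbers $\bt_n(\Gamma)\in[0,\infty]$, for which our reference is~\cite{Lueck:book}.

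L\"uck's approximation theorem~\cite{Lueck:approx} implies that $\bt_1$ is profinite among \emph{finitely presented} residually finite groups, as Bridson--Conder--Reid observed~\cite[Corollary~3.3]{BCR}. For groups that are only finitely generated, L\"uck--Osin~\cite{LO} showed that approximation can fail, and to our knowledge it has remained open whether $\bt_1$ is profinite. In higher degrees, Kammeyer--Sauer~\cite[Theorem~1]{KS}, building on work of Aka~\cite{Aka}, found for each $k\ge2$ two $S$-arithmetic groups with isomorphic completions whose only nonzero $\ell^2$-Betti numbers lie in degrees $k$ and $k+2$, respectively. Kammeyer--Kionke--Raimbault--Sauer~\cite{KKRS} then proved that among arithmetic groups with finite congruence kernel, the sign of the Euler characteristic is profinite while its value is not. They also showed that the sign is not profinite among residually finite groups with a finite classifying space.

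We settle the missing degree one, and we prescribe the values in all degrees at once. A single profinite group allows every possibility.

\begin{theorem}\label{thm:fg}
There is a residually finite group $\Lambda$ on five generators with the following property. For all $\beta_1\in[0,\infty)$ and $\beta_2,\beta_3,\ldots\in[0,\infty]$, there is a finitely generated residually finite group $\Gamma\ge\Lambda$ such that the inclusion induces an isomorphism $\widehat\Lambda\cong\widehat\Gamma$ and
\[ \bt_n(\Gamma)=\beta_n\quad\text{for all }n\ge1. \]
\end{theorem}

The range of values is optimal because an infinite finitely generated group has $\bt_0=0$ and $\bt_1<\infty$. Taking $\beta_1>4$, we also see that rank gradient and cost are not profinite: for an infinite $d$-generated group, both the rank gradient and the cost minus one lie between $\bt_1$ and $d-1$, see~\cite{Gaboriau}.

The examples of Kammeyer--Sauer are finitely presented. In that class we can prescribe the higher $\ell^2$-Betti numbers too.

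\begin{theorem}\label{thm:fp}
Fix integers $N\ge2$ and $d\ge1$, and let $\beta_1\in\frac1d\Z_{\ge0}$. There is a finitely presented residually finite group $\Omega$ with the following property. For all $\beta_2,\ldots,\beta_N\in\frac1d\Z_{\ge0}$, there is a finitely presented subgroup $\Gamma\le\Omega$ such that the inclusion induces an isomorphism $\widehat\Gamma\cong\widehat\Omega$ and
\[ \bt_n(\Gamma)=\beta_n\ \text{ for }1\le n\le N,\qquad \bt_n(\Gamma)=0\ \text{ otherwise.} \]
\end{theorem}

Together with the result of Bridson--Conder--Reid, this gives an equivalence.

\begin{corollary}
Consider finitely many finitely supported sequences $(\beta_n)_{n\ge1}$ of nonnegative rationals. They are the $\ell^2$-Betti numbers of finitely presented residually finite groups with isomorphic profinite completions if and only if they have the same first term.
\end{corollary}

Call a group \emph{$\ell^2$-acyclic} if all its $\ell^2$-Betti numbers vanish. By the corollary, this property is not profinite even among finitely presented groups. We do not know whether the completion in Theorem~\ref{thm:fp} can be made independent of $N$ and $d$, and we claim no finiteness property beyond finite presentability. Nor do we know whether $\bt_1$ is profinite among torsion-free groups.

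The groups in Theorem~\ref{thm:fg} have the form $W\rtimes\Z$, where $W$ is a Coxeter group whose generators are indexed by finitely many cosets of $\Z$ in $\Zh$. Section~\ref{sec:matrix} defines one Coxeter matrix for all cosets simultaneously. In Section~\ref{sec:completions} we show that adding a coset does not change the completion. The reason is that two involutions whose product has prime order $p$ become equal in every finite quotient of order less than $p$. In Section~\ref{sec:weights} we compute exactly how adding a coset changes the $\ell^2$-Betti numbers. The underlying principle, that relators which are high powers have little effect on $\bt_1$, is taken from Peterson--Thom~\cite{PT}, L\"uck--Osin~\cite{LO}, and Osin--Thom~\cite{OT}. Uncountable families with a common completion were constructed before by Pyber~\cite{Pyber} and Nekrashevych~\cite{Nekrashevych}; see also the recent work of Vankov~\cite{Vankov}, where profinitely closed sets of integers play a role as well.

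Theorem~\ref{thm:fp} is proved independently in Section~\ref{sec:fp}. There we use the fiber products of Platonov--Tavgen'~\cite{PlT} and Bridson--Grunewald~\cite{BG}, varying one of the two epimorphisms as Bridson does in~\cite{Bridson}. The additional point is to arrange that they intersect the $\ell^2$-acyclic group $\SL_3(\Z)$ in prescribed profinitely dense free subgroups, along which we then form HNN extensions.

\section{A Coxeter matrix on the profinite integers}\label{sec:matrix}

A \emph{Coxeter matrix} on a set $X$ is a symmetric function $m\colon X\times X\to\Z_{\ge0}$ which takes the value $1$ exactly on the diagonal. We write $0$ in place of the customary $\infty$. The elements of $X$ are called \emph{vertices}, and $v,v'$ are \emph{adjacent}, with \emph{label} $m(v,v')$, if $m(v,v')\ge2$. The associated Coxeter group is
\[ W_X=\langle X\mid (vv')^{m(v,v')}=1\text{ for }v,v'\in X\rangle. \]
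For $L\subset X$, the natural map $W_L\to W_X$ is injective. If $X$ is finite, then $W_X$ is linear and hence residually finite~\cite[Sections~4.1 and~6.12]{Davis}.

Fix primes $2=p_0<p_1<p_2<\cdots$ with $\varepsilon=\sum_{k\ge1}1/p_k\le\frac18$, and set
\[ \sigma=\sum_{k\ge0}\sum_{i\ge1}\frac1{p_kp_i}=\bigl(\tfrac12+\varepsilon\bigr)\varepsilon<\tfrac18. \]

We first place a universal graph in $\Z$. The set $T=\{0\}\cup\{j!: j\ge3\}$ is compact in $\Zh$, and $0$ is its only accumulation point. We make $T$ into a graph in which $0$ is joined to every other vertex and $T\setminus\{0\}$ spans a copy of the Rado graph. Recall that the latter contains every countable graph as an induced subgraph. Let
\[ \Delta=\{0\}\cup\{n-n' : n,n'\in T\text{ are joined}\}. \]
The positive differences of elements of $T$ are pairwise distinct, because those with larger element $j!$ lie in $[\frac34j!,j!]$. So distinct $n,n'\in T$ are joined if and only if $n-n'\in\Delta$. The joined pairs and $(0,0)$ form a closed subset of $T\times T$, as all other points are isolated. Hence $\Delta$ is closed in $\Zh$. Being countable, it is nowhere dense.

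Our parameter space is the Cantor set
\[ P=\Z_2\times\{1\}\times\{0\}\ \subset\ \Z_2\times\Z_3\times\textstyle\prod_{p\ge5}\Z_p=\Zh. \]
An element $(\xi,e,0)+n$ with $\xi\in\Z_2$ and $e,n\in\Z$ determines $n$, then $e$, and then $\xi$. This shows the following.
\begin{enumerate}[(A)]
\item The cosets $x+\Z$ for $x\in P$ are pairwise disjoint.
\item The sets $P+\Z$, $-P+\Z$, and $P-P+\Z$ are pairwise disjoint. The last one contains $\Z$.
\end{enumerate}
Choose a homeomorphism from $P$ to the Cantor set
\[ \{0,1\}^{T\setminus\{0\}}\times\prod_{k\ge1}\{1,\ldots,p_k\}. \]
It assigns to $x\in P$ a subset $S(x)\subset T$ containing $0$, and digits $1\le d_k(x)\le p_k$. We set $w(x)=\sum_{k\ge1}d_k(x)/p_k$.

\begin{lemma}\label{lem:parameters}
For every subset $S\subset T$ containing $0$ and every $w\in[\frac18,1]$, there is $x\in P$ with $S(x)=S$ and $w(x)=w$.
\end{lemma}

\begin{proof}
Start with $\rho_0=w-\varepsilon\in[0,1)$ and define $d_k=1+\lfloor p_k\rho_{k-1}\rfloor$ and $\rho_k=\rho_{k-1}-(d_k-1)/p_k$. Then $1\le d_k\le p_k$ and $0\le\rho_k<1/p_k$, so $\sum_k d_k/p_k=w$.
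\end{proof}

For $k\ge1$ let $U_k=k!\,\Zh\setminus(k+1)!\,\Zh$. These sets are nonempty, clopen, and symmetric, and they partition $\Zh\setminus\{0\}$. Let $C_k$ be the union, over all $x\in P$, of the first $d_k(x)$ terms of the sequence $x,x+1,x+2,\ldots$ that lie in $U_k$. The digit $d_k(x)$ and the residue of $x$ modulo $(k+1)!$ are locally constant in $x$. So $C_k$ is a finite union of translates of clopen subsets of $P$, and is compact. In addition, we put $U_0=\Zh$ and
\[ C_0=\{x-n : x\in P,\ n\in S(x)\}. \]
This set is compact because the condition $n\notin S(x)$ is open in $P\times T$. By~(A), we have for all $x\in P$ and $k\ge1$
\begin{equation}\label{eq:slices}
C_0\cap(x+\Z)=x-S(x),\qquad |C_k\cap(x+\Z)|=d_k(x).
\end{equation}

Once and for all, fix $z\in P$ with $S(z)=\{0\}$ and $w(z)=\frac12-\sigma$.

\begin{lemma}\label{lem:sequences}
For each $k\ge0$ there is a sequence $(u_{k,i})_{i\ge1}$ of distinct points in $(z+\Z)\cap(U_k\setminus C_k)$ whose set of accumulation points is $C_k$. Moreover, we can arrange that no two of the points $z,u_{0,1},u_{0,2},\ldots$ differ by an element of~$\Delta$.
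\end{lemma}

\begin{proof}
Fix a metric on $\Zh$ and a sequence $(\gamma_i)$ in $C_k$ which has every point of $C_k$ as a subsequential limit. Inductively choose $u_{k,i}\in(z+\Z)\cap U_k$ within distance $1/i$ of $\gamma_i$. We have to avoid the earlier points, the finite set $C_k\cap(z+\Z)$, and for $k=0$ finitely many translates of $\Delta$. This is possible because these points form a closed nowhere dense set while $z+\Z$ is dense.
\end{proof}

Define $\lambda_k\colon\Zh\to\Z_{\ge0}$ for $k\ge0$ by
\[ \lambda_k(u)=\begin{cases} p_k&\text{if }u\in C_k,\\ p_kp_i&\text{if }u=u_{k,i},\\ 0&\text{otherwise.}\end{cases} \]
The set $D_k=\{u:\lambda_k(u)\ne0\}$ is compact and lies in $P+\Z$. By~(B), it is disjoint from $-D_k$.

Now let $V=\{a_u,b_u,c_u : u\in\Zh\}$ be the disjoint union of three copies of the space $\Zh$. We define a Coxeter matrix on $V$ by the following values on pairs of distinct vertices:
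\begin{align*}
m(a_u,a_{u'})&=2\text{ if }u-u'\in\Delta,\text{ and }0\text{ otherwise},\\
m(c_u,a_{u'})&=m(c_u,c_{u'})=2,\qquad m(c_u,b_{u'})=0,\\
m(b_u,a_{u'})&=\lambda_0(u-u'),\\
m(b_u,b_{u'})&=\lambda_k(u-u')+\lambda_k(u'-u)\quad\text{if }u-u'\in U_k,\ k\ge1.
\end{align*}
In the last line, at most one summand is nonzero.

\begin{lemma}\label{lem:semicontinuous}
Each $(v,v')\in V\times V$ has a neighborhood on which all values of $m$ are multiples of $m(v,v')$.
\end{lemma}

\begin{proof}
On the diagonal there is nothing to show. For the first two lines of the definition, the claim holds because the diagonal and $\Delta$ are closed. Each function $\lambda_k$ has the corresponding property: it vanishes on the open set $\Zh\setminus D_k$, the points $u_{k,i}$ are isolated in $D_k$, and all values are multiples of the value $p_k$ on $C_k$. This settles the third line. It also settles the fourth, because $U_k$ is open and $D_k$ and $-D_k$ are disjoint compact sets.
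\end{proof}

\section{Coxeter groups and profinite completions}\label{sec:completions}

The shift $u\mapsto u+1$ of the indices preserves $m$. We thus obtain a semidirect product $W_V\rtimes\Z$, in which we denote the generator of $\Z$ by $t$. For a finite set $Y\subset P$ containing $z$, let
\[ X_Y=\{a_n,b_n,c_n : n\in\Z\}\cup\{b_u : u\in Y+\Z\},\qquad \Gamma_Y=W_{X_Y}\rtimes\Z. \]
The subgroup $\Gamma_Y\le W_V\rtimes\Z$ is generated by $t,a_0,b_0,c_0$, and the $b_x$ with $x\in Y$. In particular, $\Lambda=\Gamma_{\{z\}}$ has five generators.

\begin{proposition}\label{prop:rf}
The group $W_V\rtimes\Z$, and hence each $\Gamma_Y$, is residually finite.
\end{proposition}

\begin{proof}
Let $V_j$ be the finite set obtained from $V$ by reducing the indices modulo $j!$. Define $m_j$ on $V_j\times V_j$ as the greatest common divisor of the values of $m$ on the corresponding fiber in $V\times V$. We check that $m_j\ne1$ off the diagonal. For two distinct classes of $b$-vertices, the differences of the indices form a nonzero residue class modulo $j!$. This class lies in a single $U_k$ with $1\le k<j$, so all values of $m$ on the fiber are divisible by $p_k$. For any other two distinct classes, all values are even.

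Thus $m_j$ is a Coxeter matrix, and reduction defines a homomorphism
\[ W_V\rtimes\Z\longrightarrow W_{V_j}\rtimes\Z/j! \]
to a residually finite group. A nontrivial element of $W_V$ lies in $W_L$ for some finite $L\subset V$. By Lemma~\ref{lem:semicontinuous}, for large $j$ the set $L$ embeds in $V_j$ and $m_j$ restricts to $m$ on it. Then $W_L$ embeds in $W_{V_j}$. The elements outside $W_V$ are detected in $\Z$.
\end{proof}

Recall that a homomorphism $G\to H$ induces an isomorphism $\widehat G\cong\widehat H$ if and only if $\Hom(H,K)\to\Hom(G,K)$ is bijective for every finite group $K$.

\begin{proposition}\label{prop:completion}
The inclusion $\Lambda\le\Gamma_Y$ induces an isomorphism $\widehat\Lambda\cong\widehat{\Gamma_Y}$.
\end{proposition}

\begin{proof}
Let $K$ be a finite group of order $q$. Call two vertices of $V$ \emph{congruent} if they have the same letter and their indices agree modulo $q\Zh$.

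We claim that every homomorphism $f\colon\Gamma_Y\to K$ takes equal values on congruent vertices of $X_Y$. Within one $\Z$-orbit, this follows from $f(t)^q=1$. Given $x\in Y$, use \eqref{eq:slices} to pick $u\in C_q\cap(x+\Z)$. Then $m(b_u,b_0)=p_q$ is a prime greater than $q$, so $f(b_ub_0)=1$. Conjugation gives $f(b_{u+n})=f(b_n)$ for all $n\in\Z$. Since $u\in U_q\subset q\Zh$, the vertices $b_{u+n}$ and $b_n$ are congruent, and the claim follows. Every vertex is congruent to one with integer index, so $f$ is determined by its restriction to $\Lambda$.

Conversely, let $f\colon\Lambda\to K$ be given. By the claim for $Y=\{z\}$, the restriction of $f$ to $X_{\{z\}}$ extends uniquely to a map $f\colon V\to K$ which is constant on congruence classes. This map turns the shift into conjugation by $f(t)$, and $f(v)^2=1$ for all $v$. It remains to check the Coxeter relations for adjacent vertices of $X_Y$. Those without a $b$-vertex hold in $\Lambda$.

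For the others, conjugate by $f(t)^{-n}$ for an integer $n\equiv u'$ modulo $q\Zh$. This takes $f(b_u)f(a_{u'})$ to $f(b_{u-u'})f(a_0)$, and $f(b_u)f(b_{u'})$ to $f(b_{u-u'})f(b_0)$. So it suffices to show that
\[ \bigl(f(b_u)f(v)\bigr)^{\lambda_k(u)}=1\quad\text{for all }k\ge0\text{ and }u\in D_k, \]
where $v=a_0$ if $k=0$ and $v=b_0$ if $k\ge1$. For $u=u_{k,i}$ this is a relation of $\Lambda$. If $u\in C_k$, then by Lemma~\ref{lem:sequences} there are $i\ne i'$ with $u_{k,i}\equiv u_{k,i'}\equiv u$ modulo $q\Zh$. Hence the order of $f(b_u)f(v)$ divides $\gcd(p_kp_i,p_kp_{i'})=p_k$, as required.
\end{proof}

\section{Weights of vertices and $\ell^2$-cohomology}\label{sec:weights}

By definition, $\bt_n(G)$ is the dimension of $H_n(G;\cN G)$ over the group von Neumann algebra $\cN G$. Dimension is additive on short exact sequences and on arbitrary direct sums, and for $H\le G$ the module $H_n(H;\cN G)$ has dimension $\bt_n(H)$ \cite[Theorems~6.7 and~6.29]{Lueck:book}. If $G$ is the fundamental group of a graph of groups with vertex groups $G_v$ and edge groups $G_e$, the Mayer--Vietoris sequence therefore gives
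\begin{align}
\bt_n(G)&=\textstyle\sum_v\bt_n(G_v)&&\text{if all $G_e$ are $\ell^2$-acyclic,}\label{eq:mv1}\\
\bt_n(G)&=\textstyle\sum_e\bt_{n-1}(G_e)&&\text{if all $G_v$ are $\ell^2$-acyclic.}\label{eq:mv2}
\end{align}
We also use the K\"unneth formula, the multiplicativity of $\bt_n$ in the index of a subgroup, and the Cheeger--Gromov theorem that a group with an infinite amenable normal subgroup is $\ell^2$-acyclic \cite[Theorems~6.54 and~7.2]{Lueck:book}.

\begin{lemma}\label{lem:racg}
For all $\gamma_1,\gamma_2,\ldots\in[0,\infty]$ there is a countably infinite right-angled Coxeter group $W$ with $\bt_n(W)=\gamma_n$ for all $n\ge1$.
\end{lemma}

\begin{proof}
For $n\ge1$ and $j\ge0$, the right-angled Coxeter group
\[ (\Z/2*\Z/2*\Z/2)^n\times(\Z/2)^j \]
has $\bt_n=2^{-n-j}$, and its other $\ell^2$-Betti numbers vanish. Write each $\gamma_n$ as a countable sum of such numbers, with repetitions allowed, and take one such group for each summand. In each of them choose two noncommuting Coxeter generators, and identify these with the generators of one fixed copy of $\Z/2*\Z/2$. The resulting amalgam is a right-angled Coxeter group, and \eqref{eq:mv1} applies to it.
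\end{proof}

\begin{lemma}\label{lem:star}
Consider a Coxeter matrix on a countable set $L\sqcup\{v\}$ in which $v$ is adjacent to every vertex of $L$ and no two vertices of $L$ are adjacent. Suppose that the \emph{weight} $\omega=\sum_{l\in L}1/m(v,l)$ is at most $1$. Let $G$ be an infinite group containing $W_L$, and let $G'=G*_{W_L}W_{L\cup\{v\}}$. Then
\[ \bt_1(G')=\bt_1(G)+\frac{1-\omega}2,\qquad \bt_n(G')=\bt_n(G)\ \text{ for }n\ne1. \]
\end{lemma}

\begin{proof}
Write $W=W_{L\cup\{v\}}$, $m_l=m(v,l)$, and $\cN=\cN G'$. Let $I$ be the kernel of the augmentation $\C[W/W_L]\to\C$. The chain complex of the Bass--Serre tree of $G'$ identifies $\C G'\otimes_{\C W}I$ with the kernel of $\C[G'/G]\to\C$. So we have a long exact sequence
\[ \Tor^{\C W}_n(\cN,I)\to H_n(G;\cN)\to H_n(G';\cN)\to\Tor^{\C W}_{n-1}(\cN,I)\to\cdots. \]
As $\bt_0(G)=0$, it is enough to show that $\Tor_0$ has dimension $(1-\omega)/2$ and that the higher $\Tor$ modules vanish.

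The Davis complex $\Sigma$ of $W$ is obtained from the undirected Cayley graph by attaching one $2m_l$-gon for each coset of each dihedral group $\langle v,l\rangle$. It is contractible~\cite[Sections~7.3 and~8.2]{Davis}. Its $0$-cells and its edges with labels in $L$ form a subcomplex $\Sigma'$, which is a disjoint union of trees indexed by $W/W_L$. Hence $H_2(\Sigma,\Sigma';\C)=0$ and $H_1(\Sigma,\Sigma';\C)=I$. Consider the projections
\[ e=\frac{1-v}2,\qquad r_l=\frac1{m_l}\sum_{j=0}^{m_l-1}(vl)^j,\qquad e_l=er_l=r_le \]
in $\C W$. The stabilizer of a cell acts on its orientation by the sign character, and the $v$-edges in the boundary of the polygon of $\langle v,l\rangle$ are the translates of one oriented edge under $\langle vl\rangle$. So the cellular chain complex of $(\Sigma,\Sigma')$ is a projective resolution
\[ 0\longrightarrow\bigoplus_{l\in L}\C We_l\longrightarrow\C We\longrightarrow I\longrightarrow0, \]
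in which the first map, after rescaling, is the inclusion on each summand. The projections $e$ and $e_l$ have traces $\frac12$ and $\frac1{2m_l}$. It thus remains to prove that $\bigoplus_l\cN e_l\to\cN e$ is injective.

The presentation of $W$ shows that $W$ is the semidirect product of the free product of the cyclic groups $\langle vl\rangle$ with $\langle v\rangle$. Therefore the $r_l$ are freely independent projections, with $\tr r_l=1/m_l$. By a computation of Voiculescu, two free projections satisfy $\tr(r\wedge r')=\max\{0,\tr r+\tr r'-1\}$, see~\cite[Section~3.6]{VDN}. Suppose that $\xi_1+\cdots+\xi_j=0$, where $\xi_i\in\cN e_{l_i}\subset\cN r_{l_i}$ and the $l_i$ are distinct. The projection $r'=r_{l_2}\vee\cdots\vee r_{l_j}$ is free from $r_{l_1}$, and $\tr r_{l_1}+\tr r'\le\omega\le1$. So $r_{l_1}\wedge r'=0$. Since $\xi_1=\xi_1r_{l_1}=\xi_1r'$, we get $\xi_1=0$. Likewise all $\xi_i$ vanish.
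\end{proof}

We can now assemble the groups of Theorem~\ref{thm:fg} one orbit at a time.

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
By Lemma~\ref{lem:racg}, there is a countably infinite right-angled Coxeter group $W$ with $\bt_{n-1}(W)=4\beta_n$ for all $n\ge2$. Realize its commutation graph as an induced subgraph on a set $S\subset T\setminus\{0\}$. Write $\beta_1=\delta_1+\cdots+\delta_r$ with $r\ge0$ and distinct $\delta_j\in(0,\sigma/2)$. Lemma~\ref{lem:parameters} provides $y,x_1,\ldots,x_r\in P$ with
\[ S(y)=S\cup\{0\},\quad w(y)=1,\qquad S(x_j)=\{0\},\quad w(x_j)=\tfrac12-2\delta_j. \]
The points $y,z,x_1,\ldots,x_r$ are distinct, because $w$ takes distinct values on them. Let $Y$ be the set of these points and let $\Gamma=\Gamma_Y$. By Propositions~\ref{prop:rf} and~\ref{prop:completion}, we only have to compute $\bt_n(\Gamma)$.

We start with the vertices $a_n,c_n$ for $n\in\Z$ and add the $\Z$-orbits of
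\[ b_y,\ b_0,\ b_z,\ b_{x_1},\ \ldots,\ b_{x_r} \]
in this order. By~(B), no two $b$-vertices with indices in $\Z$ are adjacent, nor are any two with indices in $P+\Z$. Also, $b_n$ and $a_{n'}$ are never adjacent for $n,n'\in\Z$. In particular, there are no adjacencies within an added orbit. So if $X'$ arises from $X$ by adding the orbit of $v$, and $L$ is the set of neighbors of $v$ in $X$, then eliminating the generators $t^nvt^{-n}$ for $n\ne0$ from the presentation gives
\[ W_{X'}\rtimes\Z=(W_X\rtimes\Z)*_{W_L}W_{L\cup\{v\}}. \]
In each step, we read off $L$ from \eqref{eq:slices} and the definition of $m$. Note that all points $u_{k,i}$ lie in $z+\Z$, so they only matter for $v=b_z$.

\smallskip\noindent\emph{The initial group.} The group $G=\langle t,a_0,c_0\rangle$ is $\ell^2$-acyclic, because the $c_n$ generate an infinite abelian normal subgroup.

\smallskip\noindent\emph{The orbit of $b_y$.} Here $L=\{a_n:n\in S(y)\}$, and all labels are $2$. Thus $W_L\cong\Z/2\times W$ and the new group is $G*_{W_L}(W_L\times\Z/2)$. It contains the double $G*_{W_L}G$ with index two. By \eqref{eq:mv2}, its $n$-th $\ell^2$-Betti number is
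\[ \tfrac12\bt_{n-1}(W_L)=\tfrac14\bt_{n-1}(W), \]
which is $0$ for $n=1$ and $\beta_n$ for $n\ge2$.

\smallskip\noindent\emph{The orbit of $b_0$.} The neighbors lie in the orbit of $b_y$, so no two are adjacent. For each $k\ge1$, exactly $d_k(y)$ of them have label $p_k$. The weight is $w(y)=1$, and by Lemma~\ref{lem:star} no $\ell^2$-Betti number changes.

\smallskip\noindent\emph{The orbit of $b_z$.} The neighbors are the $a_n$ with $z-n\in D_0$ and the $b_n$ with $z-n\in D_k$ for some $k\ge1$, where $n\in\Z$. No two are adjacent; for the $a$-vertices this is the last assertion of Lemma~\ref{lem:sequences}. The sets $C_k$ contribute $\frac12+w(z)$ to the weight and the points $u_{k,i}$ contribute $\sigma$. So the weight is $1$, and again nothing changes.

\smallskip\noindent\emph{The orbit of $b_{x_j}$.} The neighbors are $a_0$, with label $2$, and for each $k\ge1$ exactly $d_k(x_j)$ vertices in the orbit of $b_0$, with label $p_k$. No two are adjacent, and the weight is $\frac12+w(x_j)=1-2\delta_j$. By Lemma~\ref{lem:star}, $\bt_1$ increases by $\delta_j$ and the other degrees are unaffected.

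\smallskip
After the last step, we have $\bt_1(\Gamma)=\delta_1+\cdots+\delta_r=\beta_1$ and $\bt_n(\Gamma)=\beta_n$ for all $n\ge2$.
\end{proof}

\section{Fiber products and finitely presented examples}\label{sec:fp}

Let $E=\SL_3(\Z)$. This group is perfect, residually finite, and of type $F_\infty$. It is $\ell^2$-acyclic by Borel's computation~\cite{Borel} and Gaboriau's proportionality theorem~\cite{Gaboriau}. By Soifer--Venkataramana~\cite{SV}, see also~\cite{AGS}, it has a free subgroup $F$ of finite rank $r\ge2$ which is \emph{dense}, meaning that it maps onto every finite quotient of $E$. Fix an epimorphism $\chi\colon F\to\Z$ and set
\[ H_0=E,\qquad H_k=\chi^{-1}(2k\Z)\ \text{ for }k\ge1. \]
Each $H_k$ contains $[F,F]$, which is dense because $E$ is perfect. With $\kappa=2(r-1)$, we have for all $k\ge0$
\begin{equation}\label{eq:Hk}
\bt_1(H_k)=\kappa k,\qquad \bt_n(H_k)=0\ \text{ for }n\ne1.
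\end{equation}

We will use three results from the literature.
\begin{enumerate}[(i)]
\item Every group of type $F_3$ embeds in an acyclic group of type $F_3$ without proper subgroups of finite index (Palmer--Wu~\cite{PW}). Here acyclicity refers to integral homology.
\item The quotient of a free product of finitely many finitely generated residually finite groups by finitely many relators which satisfy the condition $C'(\frac16)$ over the free product is residually finite (Einstein--Ng~\cite[Theorem~1.1]{EN}).
\item Let $A\to R$ and $B\to R$ be epimorphisms from finitely presented groups onto a group of type $F_3$. If one of the kernels is finitely generated, then the fiber product is finitely presented (Bridson--Howie--Miller--Short~\cite{BHMS}).
\end{enumerate}

\begin{lemma}\label{lem:R}
The group $E$ embeds in an acyclic group $R$ of type $F_3$ without proper subgroups of finite index, such that for each $k\ge0$ there is $\tau_k\in R$ whose centralizer in $E$ is $H_k$.
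\end{lemma}

\begin{proof}
The Brin--Thompson group $2V$ consists of the homeomorphisms of $\{0,1\}^{\mathbb N}\times\{0,1\}^{\mathbb N}$ that are locally given by replacing prefixes in the two coordinates. It is of type $F_\infty$~\cite{FMWZ}. Define $\phi\in2V$ by
\begin{align*}
(0\xi,1\eta)&\mapsto(01\xi,\eta),&(0\xi,0\eta)&\mapsto(1\xi,0\eta),\\
(11\xi,\eta)&\mapsto(1\xi,1\eta),&(10\xi,\eta)&\mapsto(00\xi,\eta).
\end{align*}
For $k\ge1$, let $Z_k$ be the set of points of the form $(00\xi,1^{k-1}0\eta)$. On such a point, iteration of $\phi$ moves the block $1^{k-1}$ to the first coordinate and back. The sets $\phi^j(Z_k)$ for $0\le j<2k$ are pairwise disjoint, and $\phi^{2k}$ is the identity on $Z_k$. Let $\tau_k\in2V$ be nontrivial and supported in $Z_k$. Then $\phi^j$ commutes with $\tau_k$ if and only if $2k$ divides $j$.

Embed $F$ in $F\times2V$ by $f\mapsto(f,\phi^{\chi(f)})$ and form the amalgam $E*_F(F\times2V)$, which is of type $F_\infty$. The element $\tau_k\in1\times2V$ is not in the amalgamated subgroup. By the normal form theorem, it commutes with no element of $E\setminus F$, so its centralizer in $E$ is $H_k$. Set $\tau_0=1$ and apply~(i).
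\end{proof}

\begin{proposition}\label{prop:Q}
There is a finitely presented residually finite group $Q$ which contains $E$ as a retract and has the following property. For each $k\ge0$ there is a finitely presented subgroup $Q_k\le Q$ such that $Q_k\cap E=H_k$ and the inclusion induces an isomorphism $\widehat{Q_k}\cong\widehat Q$.
\end{proposition}

\begin{proof}
Extend $E\le R$ to an epimorphism $\pi\colon A\to R$, where $A$ is the free product of $E$ with a free group of finite rank. We perform the Rips construction~\cite{Rips} over the free product $A*\langle y_1\rangle*\langle y_2\rangle$. Let $\rho_1,\ldots,\rho_s$ list a finite set of nontrivial normal generators of $\ker\pi$ together with the elements $hy_1h^{-1}$ and $hy_2h^{-1}$, where $h\ne1$ runs through a finite symmetric generating set of $A$. Let $B$ be the quotient by the relators
\[ \rho_\nu\,y_1y_2^{100\nu+1}\,y_1y_2^{100\nu+2}\cdots y_1y_2^{100\nu+100},\qquad \nu=1,\ldots,s. \]
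A syllable $y_2^j$ with $|j|>100$ occurs at most once in the relators and their inverses, so it is not an interior syllable of a piece. Hence pieces have at most six syllables, whereas relators have more than $200$. By~(ii), the finitely presented group $B$ is residually finite. The subgroup $M=\langle y_1,y_2\rangle$ is normal in $B$, and $\pi$ induces an epimorphism $\pi'\colon B\to R$ with kernel $M$.

Let $Q=A\times B$ and embed $E$ diagonally. The composition $Q\to A\to E$ is a retraction. The fiber product
\[ Q_k=\{(g,g')\in A\times B:\ \tau_k\pi(g)\tau_k^{-1}=\pi'(g')\} \]
is finitely presented by~(iii), and $Q_k\cap E=H_k$ by Lemma~\ref{lem:R}.

For the completions we recall the argument of~\cite{PlT,BG}. As $M$ is finitely generated, each of its finite index subgroups contains a finite index subgroup $M_0$ that is normal in $B$. The centralizer of $M/M_0$ in $B/M_0$ has finite index and therefore maps onto $R$. It is a central extension of $R$, which splits because $R$ is acyclic. So $B/M_0\cong M/M_0\times R$, and it follows that $\widehat M\to\widehat B$ is injective. It is surjective because $\widehat R=1$. The projection $Q_k\to A$ is onto with kernel $1\times M$. Comparing the exact sequence $\widehat M\to\widehat{Q_k}\to\widehat A\to1$ with $1\to\widehat B\to\widehat Q\to\widehat A\to1$ gives $\widehat{Q_k}\cong\widehat Q$.
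\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fp}]
For $2\le n\le N$, let $J_n=(\Z*\Z)^{n-2}\times\Z/(\kappa d)$. Its only nonzero $\ell^2$-Betti number is $\bt_{n-2}(J_n)=1/(\kappa d)$. Consider
\[ \Pi=\Z\times\Z/d\times\prod_{n=2}^N(Q\times J_n) \]
and the following finite family $(L_j)$ of subgroups: the factor $\Z/d$, repeated $d\beta_1$ times, and for each $n$ the subgroup $E\times J_n$ of the factor $Q\times J_n$. Define the finitely presented multiple HNN extension
\[ \Omega=\langle\Pi,(s_j)\mid [s_j,L_j]=1\text{ for all }j\rangle. \]
Each $L_j$ is a retract of the residually finite group $\Pi$, hence closed in the profinite topology. Thus a nontrivial reduced word in $\Omega$ stays nontrivial and reduced in the corresponding HNN extension of a suitable finite quotient of $\Pi$. That extension is virtually free, so $\Omega$ is residually finite.

Given $\beta_2,\ldots,\beta_N$, set
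\[ \Pi'=\Z\times\Z/d\times\prod_{n=2}^N(Q_{d\beta_n}\times J_n) \]
and
\[ \Gamma=\langle\Pi',(s_j)\mid[s_j,L_j\cap\Pi']=1\text{ for all }j\rangle. \]
By Proposition~\ref{prop:Q}, the groups $L_j\cap\Pi'$ are the $d\beta_1$ copies of $\Z/d$ and the groups $H_{d\beta_n}\times J_n$. They are finitely generated, so $\Gamma$ is finitely presented. The natural map $\Gamma\to\Omega$ takes reduced words to reduced words and is injective by Britton's lemma.

Let $f$ be a homomorphism from $\Gamma$ to a finite group. By Proposition~\ref{prop:Q}, its restriction to $\Pi'$ extends uniquely to $\Pi$. The groups $L_j\cap\Pi'$ and $L_j$ have the same image under this extension, because each $H_k$ is dense in $E$. So $f(s_j)$ commutes with the image of $L_j$, and $f$ extends uniquely to $\Omega$. This proves $\widehat\Gamma\cong\widehat\Omega$.

Finally, $\Pi'$ is $\ell^2$-acyclic because of its factor $\Z$, so \eqref{eq:mv2} applies to $\Gamma$. Each of the $d\beta_1$ edge groups $\Z/d$ contributes $1/d$ to $\bt_1(\Gamma)$. By \eqref{eq:Hk} and the K\"unneth formula, the edge group $H_{d\beta_n}\times J_n$ contributes $\kappa d\beta_n/(\kappa d)=\beta_n$ to $\bt_n(\Gamma)$. There are no other contributions.
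\end{proof}

\begin{thebibliography}{99}

\bibitem{Aka} M. Aka, \emph{Profinite completions and Kazhdan's property (T)}, Groups Geom. Dyn. \textbf{6} (2012), 221--229.

\bibitem{AGS} M. Aka, T. Gelander, and G. A. Soifer, \emph{Homogeneous number of free generators}, arXiv:1205.1140.

\bibitem{Borel} A. Borel, \emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{10} (1985), 95--105.

\bibitem{Bridson} M. R. Bridson, \emph{The strong profinite genus of a finitely presented group can be infinite}, J. Eur. Math. Soc. \textbf{18} (2016), 1909--1918.

\bibitem{BCR} M. R. Bridson, M. D. E. Conder, and A. W. Reid, \emph{Determining Fuchsian groups by their finite quotients}, Israel J. Math. \textbf{214} (2016), 1--41.

\bibitem{BG} M. R. Bridson and F. J. Grunewald, \emph{Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. (2) \textbf{160} (2004), 359--373.

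\bibitem{BHMS} M. R. Bridson, J. Howie, C. F. Miller III, and H. Short, \emph{On the finite presentation of subdirect products and the nature of residually free groups}, Amer. J. Math. \textbf{135} (2013), 891--933.

\bibitem{Davis} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{EN} E. Einstein and T. Ng, \emph{Relative cubulation of small cancellation free products}, arXiv:2111.03008.

\bibitem{FMWZ} M. G. Fluch, M. Marschler, S. Witzel, and M. C. B. Zaremsky, \emph{The Brin--Thompson groups $sV$ are of type $F_\infty$}, Pacific J. Math. \textbf{266} (2013), 283--295.

\bibitem{Gaboriau} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{95} (2002), 93--150.

\bibitem{KKRS} H. Kammeyer, S. Kionke, J. Raimbault, and R. Sauer, \emph{Profinite invariants of arithmetic groups}, Forum Math. Sigma \textbf{8} (2020), e54.

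\bibitem{KS} H. Kammeyer and R. Sauer, \emph{$S$-arithmetic spinor groups with the same finite quotients and distinct $\ell^2$-cohomology}, Groups Geom. Dyn. \textbf{14} (2020), 857--869; arXiv:1804.10604.

\bibitem{Lueck:approx} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

\bibitem{Lueck:book} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer-Verlag, Berlin, 2002.

\bibitem{LO} W. L\"uck and D. Osin, \emph{Approximating the first $L^2$-Betti number of residually finite groups}, J. Topol. Anal. \textbf{3} (2011), 153--160.

\bibitem{Nekrashevych} V. Nekrashevych, \emph{An uncountable family of 3-generated groups with isomorphic profinite completions}, Internat. J. Algebra Comput. \textbf{24} (2014), 33--46.

\bibitem{OT} D. Osin and A. Thom, \emph{Normal generation and $\ell^2$-Betti numbers of groups}, Math. Ann. \textbf{355} (2013), 1331--1347.

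\bibitem{PW} M. Palmer and X. Wu, \emph{Embedding groups into acyclic groups}, arXiv:2510.16879.

\bibitem{PT} J. Peterson and A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011), 561--592.

\bibitem{PlT} V. P. Platonov and O. I. Tavgen', \emph{Grothendieck's problem on profinite completions and representations of groups}, $K$-Theory \textbf{4} (1990), 89--101.

\bibitem{Pyber} L. Pyber, \emph{Groups of intermediate subgroup growth and a problem of Grothendieck}, Duke Math. J. \textbf{121} (2004), 169--188.

\bibitem{Rips} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.

\bibitem{SV} G. A. Soifer and T. N. Venkataramana, \emph{Finitely generated profinitely dense free groups in higher rank semi-simple groups}, Transform. Groups \textbf{5} (2000), 93--100.

\bibitem{Vankov} V. Vankov, \emph{Large profinite genus and extensions in Bestvina--Brady groups}, arXiv:2610.32775.

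\bibitem{VDN} D. V. Voiculescu, K. J. Dykema, and A. Nica, \emph{Free random variables}, CRM Monograph Series, vol.~1, American Mathematical Society, 1992.

\end{thebibliography}

\end{document}
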